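\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{con}[thm]{Control}
\numberwithin{equation}{section}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\Rad}{\mathcal{R}}

\title[The Cover Time and the Cost of Traps]{On the Cover Time and the Cost of Traps for Isotropic Random Walks in Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A random walk in an i.i.d.\ environment which is a small, statistically isotropic perturbation of simple random walk is diffusive in dimension $d\geq 3$. It is shown that, unless the local drift vanishes identically, this walk nevertheless needs time $N^d\exp((\gamma+o(1))(\log N)^{1/d})$ to cover the torus of side $N$, where $\gamma>0$ is given by a nonlinear capacity. The result is deduced from exact logarithmic asymptotics, of the form $\exp(-(I+o(1))(\log t)^d)$, for both tails of the invariant density. Asymptotics of the same form are obtained for the Green's function and for the mean sojourn times in balls.
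\end{abstract}

\maketitle

\section{Introduction}

This paper determines, in dimension $d\geq 3$, the time needed to visit every site of a large torus by the random walk with generator
\begin{equation}\label{gen}
\sum_{|e|=1}\omega_x(e)\big(u(x+e)-u(x)\big),
\end{equation}
where the probability vectors $\omega_x$ are independent with a common law $\mu$. The setting is that of Bricmont and Kupiainen \cite{BK}. Namely,
\begin{equation}\label{iso}
\mu\ \text{is invariant under the orthogonal transformations preserving}\ \Z^d,
\end{equation}
and, for a constant $\epsilon_0=\epsilon_0(d)\in(0,\frac{1}{4d}]$ fixed in Theorem \ref{induction},
\begin{equation}\label{small}
|q(e)-\tfrac{1}{2d}|\leq\epsilon_0\ \text{ for every }e\text{ and }\mu\text{-almost every }q.
\end{equation}
Balanced environments are excluded by requiring that
\begin{equation}\label{drift}
\mu\Big(\sum\nolimits_e q(e)e\neq 0\Big)>0.
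\end{equation}
No regularity of $\mu$ is assumed.

The quenched central limit theorem of \cite{BK} shows that this walk resembles simple random walk on large scales. Simple random walk covers $(\Z/N\Z)^d$ in a time of order $N^d\log N$, see Belius \cite{Belius}. The first theorem shows that an arbitrarily weak random drift increases the cover time by more than every power of $\log N$. The constants $I_+$ and $I_-$ below are defined by the variational problem (\ref{variational}) and belong to $(0,\infty)$.

\begin{thm}\label{cover}
Assume (\ref{iso}), (\ref{small}) and (\ref{drift}). Let $\mathcal{C}_N$ be the cover time of $(\Z/N\Z)^d$ by the walk started at the origin in an i.i.d.\ environment with marginal $\mu$. As $N\to\infty$, in probability under the joint law of the environment and the walk,
$$\frac{\log\mathcal{C}_N-d\log N}{(\log N)^{1/d}}\longrightarrow\Big(\frac{d}{I_-}\Big)^{1/d}.$$
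\end{thm}

The delay is caused by rare regions which repel the walk. To describe them, write $\PP=\mu^{\otimes\Z^d}$, write $P_x$ for the quenched law of the walk on $\Z^d$, $T_y$ for the hitting time of $y$, and $G(x,y)$ for the expected number of visits to $y$. The limits
\begin{equation}\label{defrho}
\capa(y)=\lim_{|x|\to\infty}|x|^{d-2}P_x(T_y<\infty)\quad\text{and}\quad\rho(y)=\lim_{|x|\to\infty}|x|^{d-2}G(x,y)=\capa(y)G(y,y)
\end{equation}
are shown to exist almost surely. A site is hard to leave when $G(y,y)$ is large, and hard to find when $\capa(y)$ is small. The ratio $\rho(0)/\EE\rho(0)$ is the invariant density of the environment seen from the particle.

\begin{thm}\label{tails}
Assume (\ref{iso}), (\ref{small}) and (\ref{drift}). Then
\begin{align*}
\lim_{h\to\infty}h^{-d}\log\PP(\rho(0)\geq e^h)&=\lim_{h\to\infty}h^{-d}\log\PP(G(0,0)\geq e^h)=-I_+,\\
\lim_{h\to\infty}h^{-d}\log\PP(\rho(0)\leq e^{-h})&=\lim_{h\to\infty}h^{-d}\log\PP(\capa(0)\leq e^{-h})=-I_-.
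\end{align*}
\end{thm}

In particular, the invariant density has moments of every positive and negative order, but is bounded neither from above nor away from zero. The constant $I_+$ also governs the sojourn times, simultaneously on all scales.

\begin{thm}\label{sojourn}
Assume (\ref{iso}), (\ref{small}) and (\ref{drift}). Let $\mathcal{S}=\sup_{L\geq1}L^{-2}\max_xE_x\tau_L$, where $\tau_L$ is the exit time from the ball of radius $L$ about the origin. Then
$$\lim_{h\to\infty}h^{-d}\log\PP(\mathcal{S}\geq e^h)=-I_+.$$
\end{thm}

The exponent $d$ is easily explained from one side. Directing the drift inward throughout a ball of radius $Ch$ creates a trap of depth $h$ at a cost $\exp(-Ch^d)$. The difficulty is to exclude cheaper traps in which the depth accumulates slowly over a much larger region. Since the walk has zero velocity, it has no preferred direction of escape which such a trap would be forced to reverse.

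The proof has three parts. First, an induction on scales shows that the exit laws from a ball of radius $L$ are Brownian up to an algebraic error, and that the Harnack inequality holds there, outside an event of probability $\exp(-L^{c})$. Second, the block averages of $\log u$, for $u$ positive and harmonic with respect to (\ref{gen}), satisfy a subadditive inequality. Each use of this inequality multiplies a stretched exponent by $d$, until the exponent $d$ is reached. It follows that a trap of depth $h$ is effectively confined to a ball of radius $O(h)$. Third, the profile of $\log u$ on that scale is analyzed. The upper bound is a compactness argument. For the lower bound, optimal blocks of environment are glued together, and a supersolution is built along with them to guarantee that the walk cannot leak through the seams.

After \cite{BK}, Bolthausen and Zeitouni \cite{BZ} compared the smoothed exit laws from balls with those of simple random walk, obtaining an error $(\log L)^{-9}$ outside an event of probability $\exp(-c(\log L)^2)$. Baur and Bolthausen \cite{BB} weakened the symmetry assumption. Baur \cite{Baur} controlled the mean sojourn times when the environment is balanced in one direction, and singled out the control of large sojourn times without that hypothesis as an open problem. Theorem \ref{sojourn} provides such a control under (\ref{iso}). For diffusions, Sznitman and Zeitouni \cite{SZ} proved the invariance principle, and Fehrman constructed the invariant measure \cite{F1} and proved the convergence of mean exit times \cite{F2}. These works do not identify the order of the above tails, and no earlier result on the cover time of this model is known to the author.

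The inward pointing traps are those of Sznitman \cite{Sz}, who used them to bound the slowdown probability of ballistic walks from below. Berger \cite{Berger} obtained upper bounds in that setting for $d\geq4$, with any exponent less than $d$. Rare local configurations are known to change cover times by powers of a logarithm on percolation clusters \cite{Abe} and on random directed graphs \cite{CQ}.

Several of the tools have precedents. Coarse graining by exits from balls, and the cancellation produced by isotropy, are used as in \cite{BZ}. The use of H\"older regularity to control second order errors comes from \cite{SZ}, and here the regularity is obtained by an iteration in the manner of Avellaneda and Lin \cite{AL}. Proposition \ref{transfer} carries a Brownian comparison from a smaller scale to a general domain at a polynomial loss, a device employed through couplings in \cite{SZ,F2}. The replication of optimal blocks follows Basu, Ganguly and Sly \cite{BGS} and Verges \cite{Verges} in first passage percolation, where capacities appear as rate constants in the work of Cosco and Nakajima \cite{CN}. No theorem from these papers is needed below.

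Section \ref{prelim} fixes the notation and defines $I_\pm$. Section \ref{scales} contains the induction, and Section \ref{green} constructs the invariant density. Traps are localized in Section \ref{oscillation}, and their probability is bounded from above in Section \ref{upper}. Theorems \ref{tails} and \ref{sojourn} are proved in Section \ref{lower}, and Theorem \ref{cover} in Section \ref{torus}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}

The closed Euclidean ball is written $B(x,r)$, and the same symbol is used for the sites it contains. For $D\subset\Z^d$, the exit and hitting times are $\tau_D$ and $T_D$, the Green's function of the walk killed upon exiting $D$ is $G_D$, and $\overline D$ consists of $D$ and its neighbors. A function is \emph{$\omega$-harmonic} or \emph{$\omega$-superharmonic} at $x$ if (\ref{gen}) is respectively zero or nonpositive. The word \emph{harmonic} alone refers to the Laplacian on $\R^d$. For smooth $f$, let
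$$[f]_{m,L}=\sum_{j=1}^mL^j\|D^jf\|_{L^\infty(\R^d)}.$$
Unless otherwise indicated, the constants $C$ and $c$ are positive and depend only on $d$.

\subsection{The Random Environment}

The following hypothesis is in force in every statement below.
\begin{equation}\label{steady}
\text{Assume }d\geq3,\ (\ref{iso}),\ (\ref{small})\text{ and }(\ref{drift}).
\end{equation}
Let $S$ be the support of $\mu$. Only environments with values in $S$ are considered. Since $\omega_x(e)\geq\frac1{4d}$, the walk follows any given path of $k$ steps with probability at least $(4d)^{-k}$, and
\begin{equation}\label{elliptic}
u(x+e)\leq4d\,u(x)\ \text{ if }u\geq0\text{ is }\omega\text{-superharmonic at }x.
\end{equation}

\subsection{The Variational Problem}

Define
$$H(p)=\min_{q\in S}\sum\nolimits_eq(e)e^{p\cdot e},\qquad\K=\{H\leq1\},\qquad\K^\circ=\{H<1\}\cup\{0\}.$$
The set $\K$ is compact. Strict convexity of each sum gives $\theta\K\subset\K^\circ$ for $\theta\in[0,1)$. By (\ref{iso}) and (\ref{drift}), the drifts of the elements of $S$ form a symmetric set which spans $\R^d$. Hence $H(p)\leq1-c(\mu)|p|$ near the origin, and $\K^\circ$ is open.

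Let $Q_m=\{1,\ldots,m\}^d$. Let $A(p,\delta,m)$ be the event that there exists $V:\overline Q_m\to\R$ with $|V(x)-p\cdot x|\leq\delta m$ such that $e^V$ is $\omega$-superharmonic on $Q_m$. The cost of the slope $p$ is the Borel function
$$\Lambda(p)=\sup_{\delta>0}\Lambda_\delta(p),\quad\text{where}\quad\Lambda_\delta(p)=\liminf_{m\to\infty}\,-m^{-d}\log\PP(A(p,\delta,m)).$$
Clearly $\Lambda(0)=0$, and Jensen's inequality gives $\Lambda(\theta p)\leq\Lambda(p)$ for $\theta\in[0,1]$.

The subdifferential $D^-\phi(\xi)$ is the set of $p$ with $\phi(\xi+v)\geq\phi(\xi)+p\cdot v+o(|v|)$. Consider Lipschitz functions $\phi:\R^d\to[0,1]$ such that $D^-\phi(\xi)\subset\K$ for every $\xi\neq0$. Let $\mathcal{A}_+$ consist of those with $\phi(0)=0$ and $\phi=1$ outside a compact set, and $\mathcal{A}_-$ of those with $\phi(0)=1$ and $\phi=0$ outside a compact set. Then
\begin{equation}\label{variational}
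I_\pm=\inf_{\phi\in\mathcal{A}_\pm}\int_{\R^d}\Lambda(D\phi(\xi))\,d\xi.
\end{equation}

Two standard facts about subdifferentials will be used, see \cite{CIL}. First, the inclusion of $D^-\phi$ in a fixed closed set, on an open set of points, is preserved by uniform limits. Second, for Lipschitz $\phi$, the functions $\phi^\kappa(\xi)=\min_{\xi'}(\phi(\xi')+|\xi-\xi'|^2/2\kappa)$ converge uniformly to $\phi$ as $\kappa\to0$. A minimizer satisfies $|\xi-\xi'|=O(\kappa)$, the vector $p=(\xi-\xi')/\kappa$ belongs to $D^-\phi(\xi')$, and
\begin{equation}\label{semiconcave}
\phi^\kappa(\xi+v)\leq\phi^\kappa(\xi)+p\cdot v+|v|^2/2\kappa.
\end{equation}

\section{The Induction on Scales and the Control of Exit Laws}\label{scales}

Two properties of a ball $B(z,L)$, with $z\in\Z^d$, are propagated. Fix $C_H$ larger than $4\cdot3^d$ and larger than twice the constant with which Control \ref{harnack} holds for simple random walk, see \cite[Section 1.7]{Lawler}.

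\begin{con}\label{compare}
For every $f\in C^3(\R^d)$, every set of sites $D\subset B(z,L)$ on which $\Delta f\leq0$, and every $x\in D$,
$$E_xf(X_{\tau_D})\leq f(x)+L^{-1/30}[f]_{3,L}.$$
\end{con}

\begin{con}\label{harnack}
Every $u\geq0$ which is $\omega$-harmonic on $B(z,L)$ satisfies
$$\max_{B(z,L/4)}u\leq C_H\min_{B(z,L/4)}u.$$
\end{con}

The ball is \emph{good} if both controls hold. This event depends only on the environment in the ball.

\begin{thm}\label{induction}
Let $c_0=\frac{1}{60(d+4)}$. There exist $\epsilon_0$ and $L_0$, depending only on $d$, such that under (\ref{steady}), for every $L\geq L_0$,
$$\PP(B(0,L)\text{ is not good})\leq\exp(-L^{c_0}).$$
\end{thm}

Some consequences of the controls are recorded first. If $u$ is $\omega$-harmonic on a good ball, then
\begin{equation}\label{decay}
\osc_{B(z,L/4)}u\leq(1-C_H^{-1})\osc_{\overline{B(z,L)}}u.
\end{equation}
Suppose that Control \ref{compare} holds, that $B(y,R)\subset B(z,L)$ and that $R\geq L/8$. Let $\mathcal{P}_{y,R}F$ be the harmonic function in $B(y,R)$ with boundary values $F$. By the Schauder estimates it has an extension $f$ with $[f]_{3,L}\leq C[F]_{4,L}$. The walk exits within distance one of the sphere, so Control \ref{compare} applied to $\pm f$ gives
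\begin{equation}\label{exitlaw}
|E_xF(X_{\tau_{B(y,R)}})-\mathcal{P}_{y,R}F(x)|\leq CL^{-1/30}[F]_{4,L}\quad\text{for }x\in B(y,R).
\end{equation}

The induction improves a weaker measure of error, which does not see the boundary layer. Let
$$\Err(z,L)=\sup\big\{|E_xf(X_{\tau_{B(z,L)}})-f(x)|\ :\ x\in B(z,L),\ f\text{ harmonic with }|f|\leq1\text{ in }B(z,3L)\big\}.$$
By the strong Markov property, the error is at most $2\Err(z,L)$ if the exit time is replaced by an earlier stopping time. A cutoff shows that large good balls satisfy $\Err(z,L)\leq L^{-1/60}$. Finally, testing with linear functions gives, for $|x-y|\leq\ell/8$,
\begin{equation}\label{quadratic}
E_x|X_{\tau_{B(y,\ell)}}|^2-|x|^2\geq(7\ell/8)^2-C\ell|x|\,\Err(y,\ell).
\end{equation}

The first proposition improves the accuracy at the expense of the probability.

\begin{prop}\label{improve}
There exists $a=a(d)>0$ such that the following holds for $L\geq C$ and $\alpha\in[\frac1{60},\frac14]$. Suppose that, for each $s\in[\sqrt L,L]$, with probability at least $1-\pi$ the ball $B(0,s)$ is good and $\Err(0,s)\leq s^{-\alpha}$. Then
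$$\PP\big(\Err(0,L)>L^{-\alpha-a/20}\big)\leq L^{d+1}\pi+\exp(-L^{a/4}).$$
\end{prop}

\begin{proof}
Fix $\beta\in(0,\frac14)$ with $1-C_H^{-1}<8^{-\beta}$. Set
$$n=L^a,\qquad\ell=L/n,\qquad r=\ell^{1-1/240},\qquad\delta=\ell^{-\alpha},$$
where $a$ is so small that $n^5\leq\ell^{\beta/240}$. Then $r\geq\sqrt L$ and $n\delta\to0$. Let $\mathcal{G}$ be the event that $B(y,s)$ is good and $\Err(y,s)\leq s^{-\alpha}$ for all sites $y\in B(0,2L)$, for $s=10\ell$ and for all $s=8^{-i}\ell\geq r$ with $i\geq0$. Its complement has probability at most $L^{d+1}\pi$.

Expanding in spherical harmonics, each test function for $\Err(0,L)$ is within $1/L$, on $B(0,2L)$, of a polynomial of degree $C\log L$. Up to an error $C/L$, it therefore suffices to consider $\exp((\log L)^C)$ deterministic test functions. Fix one of them, $f$.

\emph{The coarse grained walk.} Let $\zeta$ be a smooth radial probability density supported in $B(0,\frac18)$, and write $\zeta_s=s^{-d}\zeta(\cdot/s)$. Let $w$ be the probability on $\Z^d$ proportional to $\zeta_\ell$. Define
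$$\Pi F(x)=\sum_yw(y-x)E_xF(X_{\tau_{B(y,\ell)}}),\qquad v_y(x)=E_xf(X_{\tau_{B(y,\ell)}})-f(x).$$
For sites $x\in B(0,3L/2)$ let
$$g(x)=\sum_yw(y-x)\mathbf{1}_{\{\Err(y,\ell)\leq\delta\}}v_y(x),$$
and let $g=0$ elsewhere. On $\mathcal{G}$, $g=\Pi f-f$ in $B(0,3L/2)$. In every environment $|g|\leq C\delta/n$, and $g(x)$ depends only on the environment in $B(x,2\ell)$.

The linear functional $f\mapsto\EE g(x)$ is invariant under the lattice isometries fixing $x$. It therefore vanishes on harmonic polynomials of degree at most two, whose averages over this group are constant. The remainder in the second order Taylor expansion of $f$ is harmonic and at most $Cn^{-3}$ on $B(x,4\ell)$. Hence
\begin{equation}\label{mean}
|\EE g(x)|\leq C\delta n^{-3}.
\end{equation}

\emph{Regularity of $g$.} Work on $\mathcal{G}$. Let $x\in B(0,L)$, $|x-y|\leq\ell/4$ and $s=8^{-i}\ell\geq r$ with $i\geq1$. The $\omega$-harmonic extension of $f$ into $B(x,s)$ differs from $f$ by at most $Cs^{1-\alpha}/L\leq C\delta(s/\ell)^{1/2}$. Since $f+v_y$ is $\omega$-harmonic, $v_y$ differs from an $\omega$-harmonic function on $B(x,s)$ by the same amount. So (\ref{decay}) yields
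$$\osc_{B(x,s/4)}v_y\leq(1-C_H^{-1})\osc_{B(x,2s)}v_y+C\delta(s/\ell)^{1/2}.$$
Iterating gives $\osc_{B(x,r)}v_y\leq C\delta(r/\ell)^\beta$. A shift by at most $r$ changes $w$ by at most $Cr/\ell$ in total variation. The mollification $\tilde g(\xi)=\sum_x\zeta_r(\xi-x)g(x)$ therefore satisfies
\begin{equation}\label{mollify}
|\tilde g-g|\leq C\delta\ell^{-\beta/240}\ \text{ on the sites of }B(0,L).
\end{equation}

\emph{The corrector.} The operator $\overline\Pi F(x)=\int\zeta_\ell(y-x)\mathcal{P}_{y,\ell}F(x)\,dy$ is convolution with $\ell^{-d}k(\cdot/\ell)$, for a fixed, bounded, radial and compactly supported probability density $k$. The function $\psi=(1+|\xi|^2)^{(2-d)/2}$ is strictly superharmonic, so $\psi-k*\psi\geq ck$. It follows that $\Gamma=\sum_{j\geq1}k^{*j}\leq C\psi$. Define
$$\chi=\tilde g+\ell^{-d}\Gamma(\cdot/\ell)*\tilde g.$$
Then $\overline\Pi\chi-\chi=-\tilde g$ and $[\chi]_{4,\ell}\leq Cn^2\delta(\ell/r)^4$. On $\mathcal{G}$, (\ref{exitlaw}) and a Riemann sum in $y$ give $|\Pi\chi-\overline\Pi\chi|\leq Cn^2\delta\ell^{-1/60}$ in $B(0,L)$. Together with (\ref{mollify}), this gives
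\begin{equation}\label{residual}
|(\Pi-1)(f+\chi)|\leq Cn^2\delta\ell^{-\beta/240}\leq C\delta n^{-3}\ \text{ in }B(0,L).
\end{equation}

For a fixed site $x$, the difference $\chi(x)-\tilde g(x)$ is a linear combination of the $g(x')$ with deterministic coefficients at most $C\ell^{-d}(1+|x-x'|/\ell)^{2-d}$. By (\ref{mean}), its mean is at most $C\delta/n$ in absolute value. Group the terms into cubes of side $\ell$. The resulting variables split into $C$ independent families, and the squares of their bounds sum to at most
$$C(\delta/n)^2\sum_{j\in\Z^d,\,|j|\leq Cn}(1+|j|)^{4-2d}\leq C\delta^2/n,$$
because $d\geq3$. By Hoeffding's inequality, $|\chi(x)|\leq\delta n^{-1/3}$ with probability at least $1-C\exp(-cn^{1/3})$. Outside an event of probability $\exp(-L^{a/4})$, this holds for all sites of $B(0,2L)$ and all the chosen test functions.

\emph{Conclusion.} Suppose that this bound holds and that $\mathcal{G}$ occurs. Decompose the walk up to $\tau_{B(0,L)}$ into steps. From $x\in B(0,L-2\ell)$, take a step of $\Pi$. From any other $x\in B(0,L)$, run until the exit from $B(x,10\ell)\cap B(0,L)$.

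By (\ref{exitlaw}), a step of the second kind is the last one with probability at least $c$, so their expected number is at most $C$. Each changes the mean of $f+\chi$ by at most $C\delta n^{-1/3}$. By (\ref{quadratic}), a step of the first kind increases the mean of $|X|^2$ by at least $\ell^2/2$, so their expected number is at most $Cn^2$. Summing (\ref{residual}) over these steps,
$$\Err(0,L)\leq C\delta n^{-1/3}+C/L\leq CL^{-\alpha-a(1/3-\alpha)}\leq L^{-\alpha-a/20}.\qedhere$$
\end{proof}

The second proposition gives up accuracy, and in return tolerates polynomially many defects.

\begin{prop}\label{transfer}
Let $L\geq C$, $\ell=L^{12/13}$ and $K=\lfloor L^{1/78}\rfloor$. Suppose that the sites $y\in B(0,L)$ with $\Err(y,\ell)>\ell^{-1/4}$ are covered by $K$ balls $B(y_j,4\ell)$. Then Control \ref{compare} holds for $B(0,L)$.
\end{prop}

\begin{proof}
Let $n=L/\ell$, so that $\ell^{-1/4}=n^{-3}$ and $K^3\leq\sqrt n$. Fix $D$ and $f$ as in the control, with $[f]_{3,L}\leq1$. Define
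$$\sigma(x)=\sum_{j=1}^K\min\Big(1,\Big(\frac{\ell}{|x-y_j|}\Big)^{d-2}\Big),\qquad F(x)=f(x)-\frac{C_1|x|^2}{nL^2}+\frac{C_2K^2}{n}\sigma(x).$$
The walk is again decomposed into steps, along which $F$ will be a supermartingale.

If $x\in D$ lies in none of the $K$ balls, run until the exit from $B(x,\ell)$. On $B(x,3\ell)$, the function $f-f(x)$ is the sum of a harmonic polynomial bounded by $C$, the nonpositive term $\Delta f(x)|\cdot-x|^2/2d$, and an error $O(n^{-3})$. The last term of $F$ is harmonic and at most one there. By (\ref{quadratic}), the mean increment of $F$ is at most $(C-C_1/2)n^{-3}$, which is negative for $C_1$ large.

Otherwise $\sigma(x)\geq4^{2-d}$, and the walk is run until $\sigma\leq4^{2-d}/2$. Before that time it stays in $\bigcup_jB(y_j,8K\ell)$, so its path has diameter at most $CK^2\ell$. The first two terms of $F$ change by at most $CK^2/n$. For $C_2$ large, $F$ therefore decreases.

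Stop at the end of the step during which the walk leaves $D$. The final position is within $CK^2\ell$ of $X_{\tau_D}$. Since $0\leq\sigma\leq K$, optional stopping gives
$$E_xf(X_{\tau_D})-f(x)\leq CK^3/n\leq CL^{-1/26}\leq L^{-1/30}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{induction}]
By Taylor's formula, simple random walk satisfies Control \ref{compare} with $C/L$ in place of $L^{-1/30}$. Fix $L_0$ large. For any $L_1$, continuity of the finitely many exit laws involved gives an $\epsilon_0$ for which every ball of radius in $[L_0,L_1]$ is good. It thus suffices to deduce the bound at a scale $L\geq L_1(d)$ from the bounds on $[L_0,L^{1-c_0}]$.

Let $\ell=L^{12/13}$ and $J=\lceil5/a\rceil$. On the scales $[\ell^{2^{-J}},\ell]$, the hypothesis of Proposition \ref{improve} holds with $\alpha=\frac1{60}$ and $\pi=\exp(-L^c)$. Apply the proposition $J$ times. Each application squares the lower endpoint of the range, replaces $\alpha$ by $\min(\alpha+\frac a{20},\frac14)$, and preserves a bound $\pi\leq\exp(-L^c)$ with a smaller $c$. Hence $\PP(\Err(0,\ell)>\ell^{-1/4})\leq L^{-2d}$.

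Choose a maximal family of sites $y\in B(0,L)$ with $\Err(y,\ell)>\ell^{-1/4}$ and mutual distances greater than $4\ell$. By independence, it has at least $K$ members with probability at most $(CL^{-d})^K\leq e^{-K}$. By Proposition \ref{transfer}, Control \ref{compare} fails with probability at most $\frac12\exp(-L^{c_0})$.

For Control \ref{harnack}, let $r=L^{1-2c_0}$ and fix $k$ with $C_H(1-C_H^{-1})^{k-1}\leq\frac12$. Call a site $y$ \emph{regular} if $B(y,8^ir)$ is good for $1\leq i\leq k$. If $y$ is regular and $u\geq0$ is $\omega$-harmonic on $B(y,8^kr)$, then Control \ref{harnack} and (\ref{decay}) give
\begin{equation}\label{flat}
\tfrac12u(y)\leq u\leq\tfrac32u(y)\ \text{ on }B(y,2r).
\end{equation}
By the same count as above, for any small fixed $c'$, the irregular sites of $B(0,L)$ are covered by $c'L/r$ balls of radius $Cr$, outside an event of probability $\frac12\exp(-L^{c_0})$. There is then an $R\in[L/2,3L/4]$ such that all sites within distance $r$ of the sphere of radius $R$ are regular.

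Choose a smooth partition of unity $\{\chi_j\}$ on the unit neighborhood of this sphere, with $\chi_j$ supported in $B(y_j,2r)$ for a regular $y_j$, with $[\chi_j]_{4,r}\leq C$, and with $\chi_j\geq c$ on a cap of radius $cr$. On $B(0,L/4)$ one has $\mathcal{P}_{0,R}\chi_j\geq c(r/L)^{d-1}$. If Control \ref{compare} holds, the error in (\ref{exitlaw}) for $\chi_j$ is at most $CL^{-1/30}(L/r)^4=C(r/L)^d$. By (\ref{flat}), every $u\geq0$ which is $\omega$-harmonic on $B(0,L)$ then lies between $\frac12-o(1)$ and $\frac32+o(1)$ times $\sum_ju(y_j)\mathcal{P}_{0,R}\chi_j$ on $B(0,L/4)$. This harmonic function varies there by a factor of at most $3^d$, which proves Control \ref{harnack}.
\end{proof}

\section{The Green's Function and the Invariant Density}\label{green}

Fix $R_0=R_0(d)$ large. Let $\Rad$ be the least integer $R\geq R_0$ such that $B(y,L)$ is good for every site $y$ and integer $L$ with $L^2\geq\max(R,|y|)$. Theorem \ref{induction} implies that
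\begin{equation}\label{radius}
\PP(\Rad>R)\leq C\exp(-R^{c_0/3}).
\end{equation}

\begin{prop}\label{hitting}
Assume (\ref{steady}). Almost surely, the limit $\capa(0)$ exists and $0<\capa(0)\leq C\Rad^{d-2}$. Furthermore, for $|x|>R\geq\Rad$,
\begin{equation}\label{hitbounds}
c\capa(0)\leq|x|^{d-2}P_x(T_0<\infty)\leq C\capa(0)\quad\text{and}\quad P_x(T_{B(0,R)}<\infty)\leq C(R/|x|)^{d-2}.
\end{equation}
\end{prop}

\begin{proof}
Consider the chain which moves from $x$ to the exit point of $B(x,|x|/2)$. Stop it if it enters $B(0,R)$, and let $Y$ be its position then. This position lies in $A_R=\{R/3\leq|y|\leq R\}$.

The spherical mean of $|\cdot|^{2-d-1/60}$ over such a step exceeds its central value by $c|x|^{2-d-1/60}$. For the functions $|x|^{2-d}(1\pm|x|^{-1/60})$, cut off near the origin, the error in (\ref{exitlaw}) with $z=0$ and $L=\lceil2|x|\rceil$ is at most $C|x|^{2-d-1/30}$. These functions are therefore respectively a submartingale and a supermartingale along the chain. Since both vanish at infinity,
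\begin{equation}\label{stopped}
E_x\big(|Y|^{2-d};\ \text{the chain stops}\big)=|x|^{2-d}(1+O(R^{-1/60})).
\end{equation}
The walk cannot enter $B(0,R/3)$ before the chain stops. Using $3R$ in place of $R$ proves the second estimate in (\ref{hitbounds}).

Let $u(x)=P_x(T_0<\infty)$, and let $m(R)$ and $M(R)$ be the minimum and maximum of $|y|^{d-2}u(y)$ on $A_R$. By (\ref{stopped}) and the strong Markov property,
\begin{equation}\label{sandwich}
(1-CR^{-1/60})m(R)\leq|x|^{d-2}u(x)\leq(1+CR^{-1/60})M(R)\quad\text{for }|x|>R.
\end{equation}
A chain of Harnack inequalities gives $M(R)\leq Cm(R)$, and clearly $0<M(R)\leq R^{d-2}$. It remains only to prove that the limit exists.

By (\ref{sandwich}) and iteration of (\ref{decay}), the functions $R^{d-2}u(R\,\cdot)$ converge along a subsequence, locally uniformly on $\R^d\setminus\{0\}$, to a continuous function. By (\ref{exitlaw}) the limit has the mean value property. It is nonnegative and dominated by a multiple of $|\xi|^{2-d}$, so by B\^ocher's theorem it is such a multiple. Thus $m(R)$ and $M(R)$ have a common limit along the subsequence, and (\ref{sandwich}) completes the proof.
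\end{proof}

In particular, the walk is transient and (\ref{defrho}) defines a stationary field $\rho$. Passing to the limit in the identity $G(x,y)=\sum_eG(x,y-e)\omega_{y-e}(e)$, valid for $x\neq y$, gives $\rho(y)=\sum_e\rho(y-e)\omega_{y-e}(e)$. This is the invariance of $\rho(0)\,d\PP$ for the environment seen from the particle. Proposition \ref{hitting} also gives
\begin{equation}\label{Xi}
G(x,y)\leq\Xi(y)(1+|x-y|)^{2-d}\quad\text{and}\quad\capa(y)\leq\rho(y)\leq\Xi(y),
\end{equation}
where $\Xi$ is the stationary field with $\Xi(0)=C\Rad^{d-2}G(0,0)$.

\section{Tail Estimates for the Oscillation of Positive Solutions}\label{oscillation}

In this section all side lengths are powers of two. Let $Q(x,L)=x+\{0,\ldots,L-1\}^d$, and write $(v)_Q$ for the average of $v$ on $Q$. Define
$$Y(x,L)=\sup_u\max_{|e|=1}\big|(\log u)_{Q(x+Le,L)}-(\log u)_{Q(x,L)}\big|,$$
where $u$ ranges over the positive functions which are $\omega$-harmonic on $B(x,10dL)$.

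\begin{prop}\label{Ytail}
Assume (\ref{steady}), and let $c_1=c_0/2$. For every $L$ and every $t\geq C$,
$$\PP(Y(x,L)>t)\leq\exp(-ct^{d-c_1}L^{c_1}).$$
\end{prop}

\begin{proof}
By (\ref{elliptic}) and Theorem \ref{induction}, there is $t_0=t_0(d)$ such that
\begin{equation}\label{Yinput}
Y(x,L)\leq L\log(4d)\quad\text{and}\quad\PP(Y(x,L)>t_0)\leq\exp(-L^{c_0}).
\end{equation}
Let $L=n\ell$ with $n\geq2$. Subdividing the cubes and telescoping along rows gives
\begin{equation}\label{subadditive}
Y(x,L)\leq n^{1-d}\sum_{x'\in x+\ell\{-n,\ldots,2n-1\}^d}Y(x',\ell).
\end{equation}
The summands split into $C$ independent families. Given a large constant $C_1$ and $t\geq2C_1$, choose $n$ with $C_1n\leq t<2C_1n$. If $n>L$, then $Y(x,L)\leq t$ by (\ref{Yinput}). Otherwise $Y(x,L)>t$ forces the sum in (\ref{subadditive}) to exceed $C_1n^d$.

Consider the assertion that $\PP(Y(x,L)>t)\leq C\exp(-ct^\beta)$ for all $L$ and $t$. By (\ref{Yinput}) it holds for $\beta=c_0$. If $\beta\leq1$, a sum of at most $m$ independent variables with this tail exceeds $Cm$ with probability at most $C\exp(-cm^\beta)$. This follows by truncating at $m$ and applying the exponential Chebyshev inequality with parameter $cm^{\beta-1}$. So the assertion for $\beta\leq1$ implies the assertion for $d\beta$. After finitely many repetitions it holds for $\beta=1$, and hence for $\beta=d$.

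Now let $Z=Y(x',\ell)\mathbf{1}_{\{Y(x',\ell)>t_0\}}$. Then
$$\PP(Z>t)\leq\min\big(Ce^{-ct^2},e^{-\ell^{c_0}}\big)\leq C\exp(-ct\ell^{c_1}),$$
so that $\EE\exp(c\ell^{c_1}Z)\leq C$. For $C_1$ large, the exponential Chebyshev inequality shows that the sum in (\ref{subadditive}) exceeds $C_1n^d$ with probability at most $\exp(-cn^d\ell^{c_1})$. This is the claim.
\end{proof}

Let $u_-(x)=P_x(T_0<\infty)$ and $u_+=1-u_-$. Both functions are positive and $\omega$-harmonic away from the origin, and $G(0,0)^{-1}=\sum_e\omega_0(e)u_+(e)$. The next proposition gives the correct order of the tails, and shows that distances much larger than $h$ do not contribute to a trap of depth $h$.

\begin{prop}\label{localize}
Assume (\ref{steady}). For all large $h$,
\begin{equation}\label{order}
\PP(G(0,0)\geq e^h)+\PP(\capa(0)\leq e^{-h})\leq\exp(-ch^d).
\end{equation}
Furthermore, for every $\delta\in(0,1)$ and $M>0$ there is a $K$ such that, for all large $h$ and outside an event of probability $\exp(-Mh^d)$,
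\begin{equation}\label{far}
u_+(x)\geq e^{-\delta h}\quad\text{and}\quad u_-(x)\leq e^{\delta h}\capa(0)\quad\text{for all }|x|\geq Kh.
\end{equation}
\end{prop}

\begin{proof}
By (\ref{radius}) there is an $A$ such that, for large $h$,
\begin{equation}\label{radiush}
\PP(\Rad>h^A)\leq\exp(-h^{d+1}).
\end{equation}
Let $L_*\in[h^{A+1},2h^{A+1})$ and $Q_*=Q(20dL_*e_1,L_*)$. If $\Rad\leq h^A$, Proposition \ref{hitting} gives
\begin{equation}\label{anchor}
(\log u_+)_{Q_*}\geq-1\quad\text{and}\quad(\log u_-)_{Q_*}\leq\log\capa(0).
\end{equation}

Consider a deterministic sum containing at most $C$ variables $Y(\cdot,2^js)$ for each $j\geq0$ with $2^js\leq L_*$. If it exceeds $t\geq\sqrt h$, then some term of index $j$ exceeds $ct2^{-jc_1/(2d)}+C$. Proposition \ref{Ytail} therefore gives
\begin{equation}\label{chain}
\PP(\text{the sum exceeds }t)\leq h\exp(-ct^{d-c_1}s^{c_1}).
\end{equation}
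Call a dyadic cube $Q(x,\ell)$ \emph{distant} if $|x|\geq15d\ell$. Let $Q\subset B(0,L_*)$ be a distant cube of side $s$. It can be joined to $Q_*$ through distant cubes, at most $C$ of each size, by passing to a parent whenever possible and to a face neighbor otherwise. The averages on a cube and on its parent differ by at most the sum of $Y$ over the children of the parent. Hence $|(\log u_\pm)_Q-(\log u_\pm)_{Q_*}|$ is bounded by a sum as in (\ref{chain}).

For (\ref{order}), take $Q=Q(15dse_1,s)$ with $s$ a small multiple of $h$. Then (\ref{elliptic}) gives $|\log u_\pm(e_1)-(\log u_\pm)_Q|\leq h/4$. Apply (\ref{chain}) with $t=h/4$. The bound follows from (\ref{anchor}), since $u_-(e_1)\geq\frac1{4d}$ and $G(0,0)\leq4d/u_+(e_1)$.

For (\ref{far}), let $m$ be a large integer and $s\in[mh,2mh)$. For $1\leq j\leq m$, the $j$th \emph{shell} is the union of the dyadic cubes $Q(x,s)$ with $|x|_\infty=40djs$. Call such a cube $Q$ \emph{rough} if $\max_Q|\log u-(\log u)_Q|>\delta h/2$ for some positive $u$ which is $\omega$-harmonic on $B(x,10ds)$. For each site of $Q$, descend through the dyadic cubes containing it to a side of order $c\delta h$, and use (\ref{elliptic}) below that size. By (\ref{chain}), a cube is rough with probability at most $\exp(-c(\delta)h^d)$ for large $h$.

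Different shells depend on disjoint parts of the environment. So, outside an event of probability $\exp(-c(\delta)mh^d)$, some shell contains no rough cube. By (\ref{chain}), outside an event of probability $\exp(-c(\delta)m^{c_1}h^d)$, the averages of $\log u_\pm$ on all cubes of all shells are within $\delta h/3$ of those on $Q_*$. Choose $m$ large in terms of $\delta$ and $M$. Then (\ref{anchor}) yields the two inequalities of (\ref{far}) on one entire shell. A walk started beyond this shell must visit it before reaching the origin, so the inequalities persist beyond it.
\end{proof}

\section{The Upper Bound for the Probability of a Trap}\label{upper}

Write $F_h^+=\{G(0,0)\geq e^h\}$ and $F_h^-=\{\capa(0)\leq e^{-h}\}$. On these events, the rescaled logarithm of $u_\pm$ produces a competitor for (\ref{variational}).

\begin{prop}\label{upperbound}
Assume (\ref{steady}). Then $\limsup_{h\to\infty}h^{-d}\log\PP(F_h^\pm)\leq-I_\pm$.
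\end{prop}

\begin{proof}
Fix a sign and denote the upper limit by $-J$, which may be assumed finite. Fix $\delta\in(0,1)$, and take $K$ from Proposition \ref{localize} with $M>J$. Let $F_h$ be the intersection of $F_h^\pm$ with the event (\ref{far}).

By (\ref{elliptic}), the function $\psi_h(\xi)=h^{-1}\log u_\pm(h\xi)$ extends from $h^{-1}\Z^d\setminus\{0\}$ to a $C$-Lipschitz function on $\R^d$. On $F_h$, its restriction to $B=B(0,K+1)$ lies in a fixed compact subset of $C(B)$. A finite covering argument gives a deterministic $\psi$ such that, for every $\eta>0$,
\begin{equation}\label{profile}
\limsup_{h\to\infty}h^{-d}\log\PP\big(F_h,\ \|\psi_h-\psi\|_{L^\infty(B)}<\eta\big)=-J.
\end{equation}
In particular, $\psi$ is a uniform limit of functions $\psi_h$ arising from environments in $F_h$, with $h\to\infty$.

Suppose that a smooth function with gradient $p$ touches $\psi$ strictly from below at an interior point $\xi\neq0$. Up to an additive constant, it touches $\psi_h$ from below at lattice points tending to $\xi$. The equation for $u_\pm$ at these points gives $H(p)\leq1+o(1)$. Hence $D^-\psi(\xi)\subset\K$.

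Fix $\delta'>0$ and $T<\infty$, and let $\lambda=\min(\Lambda_{\delta'}(D\psi),T)$. By the theorems of Rademacher, Lebesgue and Vitali, there are finitely many disjoint closed cubes $D_i\subset B\setminus\{0\}$, with centers $\xi_i$ and sides $s_i$, having two properties. On $D_i$, the function $\psi$ is within $\delta's_i/4$ of its tangent plane at $\xi_i$. And $\sum_i\lambda(\xi_i)s_i^d$ is as close as desired to $\int_B\lambda$.

For $\eta$ small, the event in (\ref{profile}) implies for each $i$ a translate of $A(D\psi(\xi_i),\delta',\lfloor hs_i\rfloor-2)$ inside $hD_i$, with $V$ equal to $\log u_\pm$ minus a constant. These events are independent, so $J\geq\int_B\lambda$. Letting $T\to\infty$ and $\delta'\to0$, monotone convergence gives $J\geq\int_B\Lambda(D\psi)$.

It remains to normalize $\psi$. For the plus sign, $\psi(0)\leq-1$ and $\psi\geq-\delta$ where $|\xi|\geq K$, and one sets $\phi_0=\min((\psi+1)_+,1-\delta)$. For the minus sign, $\psi\leq\psi(0)=0$ and $\psi\leq\delta-1$ where $|\xi|\geq K$, and one sets $\phi_0=(\psi+1-\delta)_+$. Extend $\phi_0$ by a constant outside $B$. Since $\K$ is star-shaped, the constraint $D^-\psi\subset\K$ survives composition with smooth functions whose derivative lies in $(0,1]$. By uniform approximation, it survives these truncations. Therefore $\phi_0((1-\delta)\,\cdot)/(1-\delta)$ belongs to $\mathcal{A}_\pm$. As $\Lambda(0)=0$, this gives $I_\pm\leq(1-\delta)^{-d}J$, and $\delta$ was arbitrary.
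\end{proof}

\section{The Construction of Traps and Proof of the Tail Asymptotics}\label{lower}

Fix $\theta\in(\frac12,1)$ and a compact neighborhood $\K_0\subset\K^\circ$ of $\theta\K$. There are $c_*=c_*(\mu,\K_0)\in(0,1)$ and, for each $p\in\K_0\setminus\{0\}$, a set $S(p)\subset S$ such that
\begin{equation}\label{Sp}
\mu(S(p))\geq c_*\quad\text{and}\quad\sum\nolimits_eq(e)e^{p\cdot e+c_*|p|}\leq1-c_*|p|\ \text{ for }q\in S(p).
\end{equation}
Indeed, with constants depending on $\mu$ and $\K_0$, one has $H(p)\leq1-c|p|$ on $\K_0$, and $\sum_eq(e)(e^{p\cdot e}-1)$ is $C|p|$-Lipschitz in $q$. So $S(p)$ can be taken to be a ball of fixed small radius about a minimizer. By compactness of $S$, the measures of these balls are bounded below.

Say that $V$ is \emph{$p$-steep} at $x$ if $V(x+e)\leq V(x)+p\cdot e+c_*|p|$ for every $e$. In that case $e^V$ is $\omega$-superharmonic at $x$ whenever $\omega_x\in S(p)$. In particular $\Lambda\leq\log(1/c_*)$ on $\K_0$, and truncated cones of small slope show that $I_\pm<\infty$.

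The following \emph{gluing} will be used twice. Let $Q$ be a lattice cube, let $t(x)$ be the $\ell^\infty$-distance from $x$ to $\Z^d\setminus Q$, and let $w\geq4$ be an integer. Let $a$ be affine with slope $p$, and suppose that $V_{\rm out}$ and $V_{\rm in}$ are within $c_*|p|w/2$ of $a$ on $\overline Q$. The function $W=a+c_*|p|(|t-2w|-w)$ is $p$-steep. Define
\begin{equation}\label{glue}
V=\min(V_{\rm out},W)\ \text{ where }t\leq2w,\qquad V=\min(V_{\rm in},W)\ \text{ where }t\geq2w.
\end{equation}
Both expressions equal $W$ where $t=2w$. Moreover $V=V_{\rm out}$ where $t\leq2$, $V=V_{\rm in}$ where $t\geq4w$, and $|V-a|\leq c_*|p|w$. At each $x\in Q$, one of $V_{\rm out}$, $V_{\rm in}$ and $W$ agrees with $V$ at $x$ and dominates it at the neighbors of $x$. So $V$ inherits from that function its steepness at $x$, or the superharmonicity of its exponential.

Let $Z(p,m)$ be the event that there exists $V:\overline Q_m\to\R$, equal to $p\cdot x$ where $t\leq1$, such that $e^V$ is $\omega$-superharmonic on $Q_m$. Such blocks can be placed side by side without any loss.

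\begin{prop}\label{cells}
Assume (\ref{steady}), and let $\eta>0$. For each $p\in\K_0\setminus\{0\}$ there is an $m$ with $\PP(Z(p,m))\geq\exp(-(\Lambda(p)+\eta)m^d)$. Furthermore, there is an $s_0>0$ such that, if $|p|\leq s_0$, then $m$ can be chosen with $\PP(Z(p,m))\geq\exp(-\eta m^d)$.
\end{prop}

\begin{proof}
Let $\eta'$ be small, $m$ large, $w=\lceil\eta'm\rceil$ and $\delta=c_*|p|\eta'/2$. On $A(p,\delta,m)$, glue the function $V_{\rm in}$ provided by that event to $V_{\rm out}=p\cdot x$. The resulting $e^V$ can fail to be $\omega$-superharmonic only at sites with $t\leq4w$ at which $V$ is $p$-steep. Replacing the environment at exactly those sites by elements of $S(p)$ produces $Z(p,m)$. Resampling the environment on an independent, uniformly chosen subset of $\{1\leq t\leq4w\}$ preserves $\PP$. Hence
$$\PP(Z(p,m))\geq(c_*/2)^{C\eta'm^d}\,\PP(A(p,\delta,m)).$$
Fix $\eta'$, independently of $p$, so that the first factor is at least $\exp(-\eta m^d/2)$. The first claim follows from $\Lambda_\delta\leq\Lambda$.

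For the second, fix $m$ large. With probability at least $\frac12$ the ball $B(0,2dm)$ is good. For $|p|m$ small, Control \ref{compare} then shows that $V(x)=\log E_x(1+p\cdot X_{\tau_{Q_m}})$ is within $C|p|m^{29/30}+C|p|^2m^2$ of $p\cdot x$. If $m$ is large and then $s_0$ is small, this is at most $\delta m$, so $\PP(A(p,\delta,m))\geq\frac12$.
\end{proof}

A competitor in (\ref{variational}) may have plateaus and local minima, near which it cannot be made steep. These are now filled in and given a slight tilt. Fix $\phi\in\mathcal{A}_\pm$ of finite cost, and $K\geq1$ such that $\phi$ is constant on $\{|\xi|\geq K\}$. Let $\Sigma=\{0\}$ for the plus sign and $\Sigma=\{|\xi|\geq K\}$ for the minus sign, so that $\phi=0$ on $\Sigma$.

\begin{prop}\label{fill}
Let $s>0$ satisfy $\theta\K+B(0,s)\subset\K_0$. There is a Lipschitz function $\Phi$ on $\R^d$ with the following properties.
\begin{enumerate}
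\item $\Phi\geq\max(\theta\phi,\,s\dist(\cdot,\Sigma))$, and $\Phi=0$ on $\Sigma$.
\item If $0<\lambda\leq\Phi(\xi)$, there is a $\xi'$ with $|\xi'-\xi|\leq\lambda/s$ and $\Phi(\xi')\leq\Phi(\xi)-\lambda$.
\item If $\xi\notin\Sigma\cup\{0\}$ and $p\in D^-\Phi(\xi)$, then $p\in\K_0$ and $|p|\geq s$.
\item Almost everywhere, either $D\Phi=\theta D\phi$ or $|D\Phi|\leq s$.
\end{enumerate}
\end{prop}

\begin{proof}
Define
$$\Phi(\xi)=\inf_\gamma\max_t\big(\theta\phi(\gamma(t))+st\big),$$
where $\gamma$ ranges over the $1$-Lipschitz curves which start from $\xi$ at time zero and end in $\Sigma$. Property (1) is immediate. Property (2) follows by moving along nearly optimal curves for time $\lambda/s$, or until they end, and passing to a limit. It implies the bound $|p|\geq s$ in (3). Prefixing a segment to a curve gives
\begin{equation}\label{prefix}
\Phi(\xi')\leq\max\Big(\Phi(\xi),\max_{[\xi,\xi']}\theta\phi\Big)+s|\xi-\xi'|.
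\end{equation}
So $\Phi$ is Lipschitz, and is locally $s$-Lipschitz where $\Phi>\theta\phi$. This proves (4).

To finish (3), let $\Phi_\kappa$ be defined in the same way from $\phi^\kappa$. At a point $\xi$ outside an $O(\kappa)$-neighborhood of the origin, (\ref{semiconcave}) holds with some $p\in\K$. Then (\ref{prefix}) gives
$$\Phi_\kappa(\xi+v)-\Phi_\kappa(\xi)\leq(\theta p\cdot v)_++s|v|+o(|v|).$$
The leading expression is the support function of $[0,\theta p]+B(0,s)$. Hence $D^-\Phi_\kappa(\xi)\subset\K_0$. This inclusion passes to $\Phi$, since $\Phi_\kappa\to\Phi$ uniformly.
\end{proof}

\begin{prop}\label{lowerbound}
Assume (\ref{steady}). Then $\liminf_{h\to\infty}h^{-d}\log\PP(\rho(0)^{\pm1}\geq e^h)\geq-I_\pm$.
\end{prop}

\begin{proof}
Fix a small $\eta>0$. Take $s\leq\min(s_0,1)$ as in Propositions \ref{cells} and \ref{fill}, and let $r=\eta s$. The closure of $U=\{r<\Phi<\theta-r\}$ lies in $\{0<|\xi|<K\}$. Its boundary is a null set by property (3). Write $\Phi_h(x)=\Phi(x/h)$, and define the sets of sites
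$$U_h=\{r<\Phi_h<\theta-r\},\qquad\mathcal{L}=\{\Phi_h\leq r\},\qquad\mathcal{H}=\{\Phi_h\geq\theta-3r\}.$$
By property (1), $\mathcal{L}$ lies within distance $\eta h$ of $h\Sigma$. Let $x_*$ be any deterministic site with $\Phi_h(x_*)=\theta-2r+O(1/h)$. An event will be constructed on which the walk descends easily from $x_*$ to $\mathcal{L}$, but rarely climbs from $\mathcal{L}$ to $\mathcal{H}$. Below, $C_1$ and $C_2$ may depend on every parameter except $h$.

\emph{A steep function.} Let $\lambda=\Lambda(D\phi)+\eta$. By properties (3) and (4), and Proposition \ref{cells}, for almost every $\xi\in U$ there is an $m$ with $\PP(Z(D\Phi(\xi),m))\geq\exp(-\lambda(\xi)m^d)$. By Vitali's theorem, choose finitely many disjoint closed cubes $D_i\subset U$ centered at such points $\xi_i$, with sides $s_i\leq r/C$, slopes $p_i=D\Phi(\xi_i)$ and integers $m_i$, so that
$$\Big|U\setminus\bigcup\nolimits_iD_i\Big|\leq\eta,\qquad\sum_i\lambda(\xi_i)s_i^d\leq\int_U\lambda+\eta,\qquad|\Phi-a_i|\leq\frac{c_*|p_i|\eta s_i}{8}\ \text{ on }D_i.$$
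Here $a_i$ is the tangent plane at $\xi_i$.

Fix $\kappa$ small, and let $V_0(x)=h\Phi^\kappa(x/h)$. For large $h$, property (3) and (\ref{semiconcave}) show that $V_0$ is steep at each site of $U_h$, with a slope in $\K_0$ of norm at least $s$. In a lattice cube $Q^i$ of side $hs_i-O(1)$ with $\overline{Q^i}\subset hD_i$, apply (\ref{glue}) with $V_{\rm out}=V_0$, $V_{\rm in}=ha_i(\cdot/h)$ and $w=\lceil\eta s_ih\rceil$. The result is a deterministic function $V_1$ with $|V_1-h\Phi_h|\leq rh/8$. It is affine on the inner part $\{t\geq4w\}$ of each $Q^i$. At each $x\in U_h$ it is $p_x$-steep for some $p_x\in\K_0$ with $|p_x|\geq s$.

\emph{A path of descent.} Let $\nu$ be $\PP$ conditioned on $\omega_x\in S(p_x)$ for all $x\in U_h$. In these environments, (\ref{Sp}) shows that $(1-c_*s)^{-n}e^{V_1(X_n)}$ is a supermartingale up to $\tau_{U_h}$. So, with probability at least $\frac12$, the walk from $x_*$ exits $U_h$ into $\mathcal{L}$ within $C_1h$ steps.

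Partition $\Z^d$ into cubes of side $\lceil\sqrt h\rceil$, and record the cube occupied every $\lceil\sqrt h\rceil$ steps. There are at most $e^{C_2\sqrt h}$ records, and each confines the path to a tube with $O(h^{(d+1)/2})=o(h^d)$ sites. By the pigeonhole principle, there are a deterministic tube $\mathcal{T}$ and an event $E_0$, determined by the environment in $\mathcal{T}\cap U_h$, such that $\nu(E_0)\geq e^{-C_2\sqrt h}$ and, on $E_0$,
\begin{equation}\label{down}
P_{x_*}(T_{\mathcal{L}}\leq C_1h)\geq\tfrac12e^{-C_2\sqrt h}.
\end{equation}

\emph{The barrier.} Tile the part $\{t>4w\}$ of each $Q^i$ by translates of $Q_{m_i}$, discarding incomplete tiles and those which meet $\mathcal{T}$. Let $E$ be the event that each remaining tile carries a translate of $Z(p_i,m_i)$, that $\omega_x\in S(p_x)$ at every other site of $U_h$, and that $E_0$ occurs. At most $CK^d\eta h^d$ sites of $U_h$ lie outside the tiles. By independence, for large $h$,
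\begin{equation}\label{cost}
\PP(E)\geq\exp\Big(-\Big(\int\Lambda(D\phi)+C(K,c_*)\eta\Big)h^d\Big).
\end{equation}
On $E$, replace $V_1$ in each tile by the function provided by $Z(p_i,m_i)$, plus a constant. By (\ref{elliptic}), this changes $V_1$ by an amount bounded independently of $h$. The resulting $V$ satisfies $|V-h\Phi_h|\leq rh/4$, and $e^V$ is $\omega$-superharmonic on $U_h$. Optional stopping gives, for every $x\in\mathcal{L}$,
\begin{equation}\label{up}
P_x(\text{the walk reaches }\mathcal{H}\text{ before returning to }\mathcal{L})\leq e^{-(\theta-5r)h}.
\end{equation}

\emph{The plus sign.} Here $\mathcal{L}\subset B(0,\eta h)$. By ellipticity, an excursion from the origin visits $\mathcal{L}$ at most $e^{C\eta h}$ times on average. An infinite excursion must reach $\mathcal{H}$. So (\ref{up}) gives $G(0,0)\geq e^{(\theta-C\eta)h}$ on $E$.

For $y$ in the finite set $D=\mathcal{L}\cup U_h$, let
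$$\mathfrak{h}(y)=\limsup_{|z|\to\infty}|z|^{d-2}P_z(T_D<\infty,\ X_{T_D}=y).$$
These variables depend only on the environment outside $D$. They satisfy
$$\mathfrak{h}(y)P_y(T_0<\infty)\leq\capa(0)\leq\sum_{y'\in D}\mathfrak{h}(y').$$
Since $\capa(0)>0$ almost surely, there is a deterministic $y_*$ on the inner boundary of $D$ such that $E'=\{\mathfrak{h}(y_*)\geq h^{-d-1}\}$ has probability at least $h^{-d-1}$. By property (2), the site $x_*$ can be chosen within distance $\eta h+O(1)$ of $y_*$. On $E\cap E'$, ellipticity and (\ref{down}) give $\capa(0)\geq e^{-C\eta h}$. Therefore $\rho(0)\geq e^{(\theta-C\eta)h}$.

\emph{The minus sign.} Here $\mathcal{L}\subset\{|x|\geq(K-\eta)h\}$. Let $B=B(0,Kh+1)$, and let $E'$ be the event that
$$\limsup_{|z|\to\infty}|z|^{d-2}P_z(T_B<\infty)\leq h^d\quad\text{and}\quad P_x(T_B=\infty)\geq h^{-1}\ \text{ for }|x|\geq(K+\eta)h.$$
It depends only on the environment outside $B$. For large $h$ it contains $\{\Rad\leq h\}$, by (\ref{hitbounds}) and a chain of Harnack inequalities on balls of radius $\lfloor\eta h/2\rfloor$. So $\PP(E')\geq\frac12$.

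Work on $E\cap E'$. From any $x\in\mathcal{L}\cap B$, with probability at least $e^{-C\eta h}$ the walk leaves $B$ forever within $Ch$ steps. By (\ref{down}), the same holds from $x_*$ within $(C+C_1)h$ steps. Hence $G(x,x)\leq e^{C\eta h}$ at all of these sites. Decomposing at the last visit to $\mathcal{L}$ before $T_{\mathcal{H}}$, and using (\ref{up}), gives for $z\notin B$
$$P_z(T_{x_*}<\infty)\leq P_z(T_B<\infty)\sum_{x\in\mathcal{L}\cap B}G(x,x)\,e^{-(\theta-5r)h}.$$
Therefore $\rho(x_*)=\capa(x_*)G(x_*,x_*)\leq e^{-(\theta-C\eta)h}$.

In both cases $E$ and $E'$ are independent, and $\PP(E')\geq h^{-d-1}$. By stationarity,
$$\PP\big(\rho(0)^{\pm1}\geq e^{(\theta-C\eta)h}\big)\geq h^{-d-1}\PP(E).$$
In view of (\ref{cost}), the claim follows by letting $\eta\to0$, then $\theta\to1$, and optimizing over $\phi$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{tails} and \ref{sojourn}]
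Since $\capa(0)\leq\rho(0)$, Propositions \ref{upperbound} and \ref{lowerbound} give both limits involving $I_-$. By (\ref{Xi}) and (\ref{radiush}),
\begin{equation}\label{XiG}
\rho(0)\leq\Xi(0)\leq Ch^{A(d-2)}G(0,0)
\end{equation}
outside an event of probability $\exp(-h^{d+1})$. The same two propositions therefore give both limits involving $I_+$. The constants were shown above to be finite, and they are positive by (\ref{order}). This proves Theorem \ref{tails}.

By (\ref{Xi}) and H\"older's inequality,
\begin{equation}\label{holder}
E_x\tau_L\leq\sum_{|y|\leq L}\Xi(y)(1+|x-y|)^{2-d}\leq CL^2\Big(L^{-d}\sum_{|y|\leq L}\Xi(y)^d\Big)^{1/d}.
\end{equation}
The maximal ergodic inequality then gives $\PP(\mathcal{S}\geq Ct)\leq Ct^{-d}\,\EE(\Xi(0)^d;\ \Xi(0)>t)$. By (\ref{XiG}) and Theorem \ref{tails}, this is at most $\exp(-(I_+-o(1))(\log t)^d)$.

Conversely, suppose that $\Rad\leq h^A$ and let $L=Ch^A$. By (\ref{hitbounds}), the walk returns to the origin after $\tau_L$ with probability at most $\frac12$. So $E_0\tau_L\geq G(0,0)/2$, and $\mathcal{S}\geq ch^{-2A}G(0,0)$. The lower bound in Theorem \ref{sojourn} now follows from (\ref{radiush}) and Theorem \ref{tails}.
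\end{proof}

\section{The Cover Time}\label{torus}

On the torus, a site $y$ is found after roughly $N^d/\capa(y)$ steps. To make this precise, the capacity is replaced by a local quantity. With $u_-$ as before, $P_x(T_0<\tau_{B(0,R)})$ lies between $u_-(x)-\max_{|z|>R}u_-(z)$ and $u_-(x)$. By (\ref{hitbounds}) there is thus a $b=b(d)\in(0,\frac12)$ such that, whenever $\Rad<bR/2$,
\begin{equation}\label{killed}
c\capa(0)\leq R^{d-2}P_x(T_0<\tau_{B(0,R)})\leq C\capa(0)\quad\text{for }bR/2\leq|x|\leq bR.
\end{equation}

\begin{proof}[Proof of Theorem \ref{cover}]
Fix a small $\eta>0$, and let $h_N=(d\log N/I_-)^{1/d}$ and $R=N/10$. By (\ref{radius}), there is a power $\ell$ of $\log N$ with $\PP(\Rad\geq b\ell/2)\leq N^{-2d}$. For a site $y$ of the torus define
$$\kappa(y)=\ell^{d-2}P_{y+\lfloor b\ell\rfloor e_1}(T_y<\tau_{B(y,\ell)}),\qquad\Xi_N(y)=\max_x\,(1+|x-y|)^{d-2}G_{B(y,2R)}(x,y).$$
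The environment in a ball of radius $2R$ has the same law on the torus as on $\Z^d$. With probability tending to one, it has the following properties.
\begin{enumerate}
\item For all $y$, for $R'\in\{R,R/4\}$ and for $bR'/2\leq|x-y|\leq bR'$,
$$c\kappa(y)N^{2-d}\leq P_x(T_y<\tau_{B(y,R')})\leq C\kappa(y)N^{2-d}.$$
\item Every $y$ satisfies $\kappa(y)\geq e^{-(1+\eta)h_N}$, and some $y_0\notin B(0,R)$ satisfies $\kappa(y_0)\leq e^{-(1-\eta)h_N}$.
\item $\sum_y(\Xi_N(y)^d+\kappa(y)^{-1})\leq N^d\log N$.
\item Every ball of radius $\lfloor bR/10\rfloor$ is good.
\end{enumerate}
Indeed, (1) and (4) follow from (\ref{killed}), Theorem \ref{induction} and a union bound. By (\ref{killed}) and Theorem \ref{tails},
$$\PP\big(\kappa(0)\leq e^{-(1\pm\eta)h_N}\big)=N^{-d(1\pm\eta)^d+o(1)}.$$
This gives (2), by a union bound and by independence over $c(N/\ell)^d$ disjoint balls. Finally, $\Xi_N(0)^d$ and $\min(\kappa(0)^{-1},N)$ have bounded expectations by (\ref{radius}), (\ref{Xi}), (\ref{order}) and (\ref{killed}). So (3) follows from (2) and Markov's inequality.

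Fix such an environment. As in (\ref{holder}), property (3) gives, for all $x$ and $z$,
\begin{equation}\label{timeup}
E_x\tau_{B(z,R)}\leq CN^2\log N.
\end{equation}
Counting visited sites with (1), and then using (3) and the Cauchy--Schwarz inequality,
$$E_z\tau_{B(z,R/2)}\geq cN^{2-d}\sum_{bR/8\leq|y-z|\leq bR/4}\kappa(y)\geq\frac{cN^2}{\log N}.$$
By (\ref{timeup}) and the Markov property, the second moment of this exit time is at most $CN^4(\log N)^2$. The Paley--Zygmund inequality yields
\begin{equation}\label{timelow}
P_z\big(\tau_{B(z,R/2)}\geq cN^2/\log N\big)\geq c(\log N)^{-4}.
\end{equation}

\emph{The lower bound.} Consider the successive excursions which begin when the walk enters $B(y_0,bR)$ and end when it exits $B(y_0,R)$. Let $J=\lfloor N^{d-2}e^{(1-2\eta)h_N}\rfloor$. By (1) and (2), one of the first $J$ excursions visits $y_0$ with probability at most $Ce^{-\eta h_N}$. Each excursion leaves the ball of radius $R/2$ about its starting point. By (\ref{timelow}) and the strong Markov property, with probability tending to one the first $J$ excursions last at least $cJN^2(\log N)^{-5}$ steps in total. Since $\log\log N=o(h_N)$, it follows that $\mathcal{C}_N\geq N^de^{(1-3\eta)h_N}$ with probability tending to one.

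\emph{The upper bound.} Fix $y$. By (4) and (\ref{exitlaw}), from any site, at most $C$ successive exits from balls of radius $\lfloor bR/10\rfloor$ bring the walk to the annulus $bR/2\leq|x-y|\leq bR$ with probability at least $c$. If they do, continue until the walk hits $y$ or exits $B(y,R)$. Such an attempt has mean duration at most $CN^2\log N$ by (\ref{timeup}). It finds $y$ with probability at least $c\kappa(y)N^{2-d}$ by (1). Repeating the attempt and using (2),
$$\max_{x,y}E_xT_y\leq t_N:=CN^de^{(1+\eta)h_N}\log N.$$
By the Markov property, $P_0(\mathcal{C}_N>k\lceil2t_N\rceil)\leq N^d2^{-k}$. Taking $k$ to be a large multiple of $\log N$ gives $\mathcal{C}_N\leq N^de^{(1+2\eta)h_N}$ with probability tending to one. As $\eta$ was arbitrary, the theorem is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abe} Y. Abe, Effective resistances for supercritical percolation clusters in boxes, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 51 (2015).

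\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} 40 (1987).

\bibitem{BGS} R. Basu, S. Ganguly and A. Sly, Upper tail large deviations in first passage percolation, \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{Baur} E. Baur, An invariance principle for a class of non-ballistic random walks in random environment, \emph{Probab. Theory Related Fields} 166 (2016).

\bibitem{BB} E. Baur and E. Bolthausen, Exit laws from large balls of (an)isotropic random walks in random environment, \emph{Ann. Probab.} 43 (2015).

\bibitem{Belius} D. Belius, Gumbel fluctuations for cover times in the discrete torus, \emph{Probab. Theory Related Fields} 157 (2013).

\bibitem{Berger} N. Berger, Slowdown estimates for ballistic random walk in random environment, \emph{J. Eur. Math. Soc.} 14 (2012).

\bibitem{BZ} E. Bolthausen and O. Zeitouni, Multiscale analysis of exit distributions for random walks in random environments, \emph{Probab. Theory Related Fields} 138 (2007).

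\bibitem{BK} J. Bricmont and A. Kupiainen, Random walks in asymmetric random environments, \emph{Comm. Math. Phys.} 142 (1991).

\bibitem{CQ} P. Caputo and M. Quattropani, Stationary distribution and cover time of sparse directed configuration models, \emph{Probab. Theory Related Fields} 178 (2020).

\bibitem{CN} C. Cosco and S. Nakajima, A variational formula for large deviations in first-passage percolation under tail estimates, arXiv:2101.08113.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem{F1} B. J. Fehrman, On the existence of an invariant measure for isotropic diffusions in random environment, arXiv:1404.5274.

\bibitem{F2} B. J. Fehrman, On the exit time and stochastic homogenization of isotropic diffusions in large domains, arXiv preprint (2016).

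\bibitem{Lawler} G. F. Lawler, \emph{Intersections of Random Walks}, Birkh\"auser, 1991.

\bibitem{Sz} A.-S. Sznitman, Slowdown estimates and central limit theorem for random walks in random environment, \emph{J. Eur. Math. Soc.} 2 (2000).

\bibitem{SZ} A.-S. Sznitman and O. Zeitouni, An invariance principle for isotropic diffusions in random environment, \emph{Invent. Math.} 164 (2006).

\bibitem{Verges} J. Verges, Large deviation principle at speed $n^d$ for the random metric in first-passage percolation, arXiv:2404.09589.

\end{thebibliography}

\end{document}
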